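\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\tto}[1]{\stackrel{#1}{\longrightarrow}}
\newcommand{\err}{\operatorname{err}}

\begin{document}

\title[The Quantum Hell--Ne\v{s}et\v{r}il Theorem]{The Quantum Hell--Ne\v{s}et\v{r}il Theorem via Clifford Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every fixed graph $H$, the complexity of deciding whether a graph $G$ has a quantum homomorphism to $H$. For bipartite $H$ the problem is easy. For every other $H$ we give a polynomial time reduction from 3-coloring that is valid in the classical, finite dimensional, approximate, commuting and C$^*$ models at once. It follows that deciding whether the C$^*$-algebra $\cl A(G,H)$ has a finite dimensional representation is RE-complete, and that deciding whether it has a trace, or exists at all, is coRE-complete. The approximate model is $\Pi_2$-complete. This proves the conjectured quantum analogue of the Hell--Ne\v{s}et\v{r}il theorem. Finally, we show that the finite dimensional problem remains hard with a constant gap.
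\end{abstract}

\maketitle

\section{Introduction}

Let $G$ and $H$ be finite simple graphs. For fixed $H$, Hell and Ne\v{s}et\v{r}il \cite{HN} proved that deciding whether there is a homomorphism $G\to H$ takes polynomial time if $H$ is bipartite and is NP-complete otherwise. Quantum homomorphisms were introduced by Man\v{c}inska and Roberson \cite{MR}, and Ortiz and Paulsen \cite{OP} organized their various forms around one C$^*$-algebra $\cl A(G,H)$. They showed that classical, quantum and quantum commuting homomorphisms correspond to abelian representations, finite dimensional representations and traces of this algebra. For $H=K_3$ they deduced that the first problem is NP-complete and the second is NP-hard. They left open the complexity of deciding whether $\cl A(G,H)$ exists.

The target $K_3$ is now well understood. Building on work of Ji \cite{Ji}, Harris \cite{Ha} encoded every synchronous game in a 3-coloring game, and Culf and Mastel \cite{CM} proved RE-completeness with a constant gap. Other targets have been treated one family at a time. In the oracular model, where measurements at adjacent vertices must commute, RE-completeness is known for complete graphs \cite{CDVZ}, for odd cycles \cite{CJM}, and for Kneser graphs and several other families coming from association schemes \cite{CHJKM}. Without that requirement, complete graphs were settled only recently, by Culf \cite{Cu} and by Kidmose-Frederiksen and Nielsen \cite{KN}. The latter authors conjecture that the problem is undecidable for every non-bipartite $H$ \cite[Conjecture 4.1]{KN}.

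We prove this conjecture, with or without the oracular requirement, and find the exact complexity in each model. For every non-bipartite $H$ we construct, in polynomial time from a graph $F$, a graph $F_N$ such that
\[
F\tto{t}K_3\iff F_N\tto{t}H\qquad\text{for all } t\in\{l,q,qa,qc,C^*\}.
\]
This is Theorem~\ref{main}. The resulting classification is Theorem~\ref{dichotomy}, and the gapped version is Corollary~\ref{gap}. The classical dichotomy is not used, and the case $t=l$ reproves it.

The usual route to such results is a commutativity gadget. By \cite{CJM,CDZ}, such a gadget exists only when the quantum homomorphisms from powers of $H$ to $H$ are commutative, and this already fails for $K_4$ \cite{CDVZ}. We take a different route. We use the Lov\'asz theta function to attach to every such homomorphism a family of \emph{anticommuting} operators. Their squares commute and form a probability vector of bounded entropy, from which a 3-coloring can be extracted. No trace is needed for this, which is why the C$^*$ model is covered.

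Several ingredients have precedents. The closest is \cite{CHJKM}, where equality in Schrijver's theta bound is used to linearize quantum homomorphisms from powers of certain special graphs. Classical spectral arguments on graph powers appear in \cite{ADFS,GRRSV}, and Kun and Szegedy \cite{KS} gave an analytic proof of the classical dichotomy. Turning unit vectors into anticommuting operators goes back to Tsirelson \cite{Ts}. Our graph $F_N$ is a layered form of the standard construction in \cite{BBKO}, and the layers play a role like that in \cite{BK}. The results that we quote are collected in the appendix.

\section{The Homomorphism Game}

All graphs are finite, simple and nonempty, and $v\sim w$ denotes adjacency. A {\bf PVM} is a finite family of projections with sum $1$. A {\bf tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$.

\begin{defn}
Let $\cl M$ be a nonzero von Neumann algebra. A {\bf strategy} for $(G,H)$ in $\cl M$ consists of a PVM $\{E_{v,x}\}_{x\in V(H)}$ in $\cl M$ for each $v\in V(G)$. It is a {\bf representation} of $(G,H)$ if
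\[
E_{v,x}E_{w,x'}=0\qquad\text{whenever } v\sim w \text{ and } x\nsim x'.
\]
A representation is {\bf oracular} if the PVMs at adjacent vertices commute.
\end{defn}

The algebra $\cl A(G,H)$ of \cite{OP} is the universal C$^*$-algebra for these relations, and it is said to {\bf exist} if there is a representation. We write $G\tto{t}H$ if there is a representation in some $\cl M$ of the following kind:
\begin{itemize}
\item $t=l$: $\cl M=\bb C$, so that this is the classical relation $G\to H$;
\item $t=q$: $\cl M$ is finite dimensional;
\item $t=qa$: $\cl M$ is tracial and embeds, preserving the trace, in an ultrapower $\cl R^\omega$ of the hyperfinite II$_1$ factor;
\item $t=qc$: $\cl M$ is tracial;
\item $t=C^*$: $\cl M$ is arbitrary.
\end{itemize}
By \cite[Theorem 4.7]{OP} and \cite{KPS}, the first four agree with the definitions by winning correlations. Each class of algebras is closed under spatial tensor products. Each class except the first is also closed under passing to a nonzero {\bf corner} $PM_k(\cl M)P$, where $P$ is a projection in $M_k(\cl M)$.

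The next two facts are known (see \cite{MR,Ji}), and we include the short proofs.

\begin{prop}\label{bip}
If $H$ is bipartite and $G\tto{C^*}H$, then $G\to H$.
\end{prop}
\begin{proof}
Let $\epsilon:V(H)\to\{\pm1\}$ be a proper coloring and put $S_v=\sum_x\epsilon(x)E_{v,x}$. These are self-adjoint unitaries, and $v\sim w$ gives $S_vS_w=-1$, that is, $S_w=-S_v$. Hence $G$ has no odd cycle, which suffices if $H$ has an edge. If $H$ has no edge, then $v\sim w$ would give $1=\sum_{x,x'}E_{v,x}E_{w,x'}=0$, so $G$ has no edge either.
\end{proof}

\begin{lemma}\label{K3}
Every representation of $(F,K_3)$ is oracular.
\end{lemma}
\begin{proof}
Let $y\sim z$ and let $\alpha\neq\alpha'$ be colors. The product $E_{y,\alpha}E_{z,\beta}E_{y,\alpha'}$ vanishes for $\beta\in\{\alpha,\alpha'\}$. Its sum over all three values of $\beta$ is zero, so it vanishes for the third value too. Thus $E_{z,\beta}$ is block diagonal with respect to the PVM at $y$.
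\end{proof}

\section{Quantum Homomorphisms and Vector Colorings}

From now on, except in Theorem~\ref{dichotomy}, $H$ is a fixed non-bipartite graph. Put
\[
d=|V(H)|,\qquad \lambda=-\frac1{\vartheta(\overline H)-1}.
\]
By (A1) in the appendix there are unit vectors $u_x\in\bb R^d$, $x\in V(H)$, with $\langle u_x,u_{x'}\rangle=\lambda$ whenever $x\sim x'$. The value $\lambda=-1$ is impossible on an odd cycle, so
\[
-1<\lambda<0.
\]
This is the only use of the hypothesis on $H$.

\begin{lemma}\label{T}
There are an induced subgraph $D$ of $H$, a probability measure $\mu$ on $V(D)$ with full support, and a real matrix $T$ indexed by $V(D)$ such that:
\begin{enumerate}
\item $T(a,b)=0$ unless $a\sim b$;
\item $T$ is self-adjoint on $L^2(\mu)$ and $T1=1$;
\item the eigenvalues of $T$ on the functions of mean zero lie in $[\lambda,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (A2) there is a real symmetric matrix $W$, supported on the edges of $H$, with largest eigenvalue $1$ and least eigenvalue $\lambda$. Choose a real unit vector $\zeta$ with $W\zeta=\zeta$ and with minimal support. Let $D$ be the subgraph induced on this support, and let $W_0$ be the corresponding principal submatrix. The spectrum of $W_0$ lies in $[\lambda,1]$.

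A vector fixed by $W_0$, extended by zero, maximizes the Rayleigh quotient of $W$ and so is fixed by $W$. If there were two independent such vectors, a linear combination would have smaller support than $\zeta$. Hence $1$ is a simple eigenvalue of $W_0$. Set $\mu(a)=\zeta_a^2$ and $T(a,b)=\zeta_a^{-1}W_0(a,b)\zeta_b$. Multiplication by $\zeta$ is a unitary from $L^2(\mu)$ to $\ell^2(V(D))$ that carries $T$ to $W_0$ and $1$ to $\zeta$.
\end{proof}

The entries of $T$ may be negative. Since its rows sum to $1$, the graph $D$ has no isolated vertex.

Given a strategy for $(G,H)$ in $\cl M\subseteq B(\cl H)$, define
\[
U(v)=\sum_x u_x\otimes E_{v,x}:\cl H\to\bb C^d\otimes\cl H.
\]
This is a column of $d$ self-adjoint elements of $\cl M$. We have $U(v)^*U(w)=\sum_{x,x'}\langle u_x,u_{x'}\rangle E_{v,x}E_{w,x'}$. So, for a representation,
\begin{equation}\label{UU}
U(v)^*U(v)=1,\qquad U(v)^*U(w)=\lambda1\quad\text{for } v\sim w.
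\end{equation}

For a nonempty finite set $I$, the {\bf power} $D^I$ is the graph on the functions $v:I\to V(D)$ in which $v\sim w$ if and only if $v(i)\sim w(i)$ for all $i$. We give its vertex set the measure $\mu^I$ and write $T_I=T^{\otimes I}$. The matrix $T_I$ is supported on the edges of $D^I$ and its rows sum to $1$. For a strategy for $(D^I,H)$, define
\begin{equation}\label{Xdef}
X_i(a)=\bb E\,[\,U(v)\mid v(i)=a\,],\qquad i\in I,\ a\in V(D).
\end{equation}
The entries $X_i^1(a),\dots,X_i^d(a)$ of this column are self-adjoint.

\begin{prop}\label{linear}
For every representation of $(D^I,H)$ we have:
\begin{enumerate}
\item $U(v)=\sum_iX_i(v(i))$, where each $X_i$ has mean zero and $TX_i=\lambda X_i$;
\item $X_i(a)^*X_j(b)=0$ for all $i\neq j$ and all $a,b\in V(D)$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose an orthonormal eigenbasis for $T$ that contains the constant function $1$. Products of these functions form an eigenbasis for $T_I$. A nonconstant factor has its eigenvalue in $[\lambda,1)\subset(-1,1)$. If there are two or more nonconstant factors and the product of their eigenvalues is negative, then one of them has modulus at most $|\lambda|$ and another has modulus less than $1$, so the product exceeds $\lambda$. Therefore $T_I\geq\lambda$, and $\ker(T_I-\lambda)$ consists of sums of one-variable functions from $\ker(T-\lambda)$.

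Let $h\in\cl H$ be a unit vector. By \eqref{UU}, the function $v\mapsto U(v)h$ has norm one in $L^2(\mu^I;\bb C^d\otimes\cl H)$, and
\[
\langle T_IUh,Uh\rangle=\sum_{v,w}\mu^I(v)T_I(v,w)\langle U(w)h,U(v)h\rangle=\lambda.
\]
Hence it lies in $\ker(T_I-\lambda)$. Its one-variable summands have mean zero, so they are given by \eqref{Xdef}. This proves (1).

Fix $i\neq j$ and put $Y(a,b)=X_i(a)^*X_j(b)$. Let $\bb E_i$ denote integration over the $i$th variable. Expand $U(v)^*U(v)=1$ using (1), and apply $(1-\bb E_i)(1-\bb E_j)$. This kills every term that does not involve both $i$ and $j$, and fixes the other two. We obtain
\[
Y(a,b)+Y(a,b)^*=0.
\]
Next regard $U(v)^*U(w)=\lambda1$ as an identity in the directed edges $(v(n),w(n))$, $n\in I$, of $D$. The signed measure $\mu(a)T(a,a')$ on directed edges has total mass $1$, and both of its marginals are $\mu$. The same operation, with this measure in place of $\mu$, gives
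\[
Y(a,b')+Y(a',b)^*=0\qquad\text{whenever } a\sim a' \text{ and } b\sim b'.
\]
Thus $Y(a,b')=Y(a',b)$ for such vertices. Multiply by $T(a,a')T(b',b)$ and sum over $a'$ and $b$. By (1) the result is $Y(a,b')=\lambda^2Y(a,b')$. Since $\lambda^2<1$, we have $Y=0$.
\end{proof}

\section{Clifford Algebras and Graph Homomorphisms}

Let $k=2^d$, and let $\gamma_1,\dots,\gamma_d\in M_k$ be pairwise anticommuting self-adjoint unitaries. For a real vector $u$, the matrix $\gamma(u)=\sum_mu^m\gamma_m$ satisfies $\gamma(u)^2=\|u\|^2\,1$. Fix a vertex $o$ of $D$. For a strategy for $(D^I,H)$ in $\cl M$, define elements of $M_k(\cl M)$ by
\begin{equation}\label{pdef}
A_i(a)=\sum_{m=1}^d\gamma_m\otimes X_i^m(a),\qquad A_i=A_i(o),\qquad p_i=A_i^2.
\end{equation}
Each $A_i(a)$ is an average of the self-adjoint unitaries $A(v)=\sum_x\gamma(u_x)\otimes E_{v,x}$. Hence $0\le p_i\le1$.

\begin{thm}\label{clifford}
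For every representation of $(D^I,H)$, the operators $A_i$ pairwise anticommute, the operators $p_i$ commute, and
\[
\sum_{i\in I}p_i=1,\qquad \sum_{i\in I}p_i^{1/2}\le\sqrt d.
\]
If $\cl M=\bb C$, then each $p_i$ is a scalar.
\end{thm}
\begin{proof}
By Proposition~\ref{linear}(1), $A(v)=\sum_iA_i(v(i))$. Applying $(1-\bb E_i)(1-\bb E_j)$ to $A(v)^2=1$ shows that $A_i(a)$ and $A_j(b)$ anticommute for $i\neq j$. It follows that every $p_i$ commutes with every $A_j$, and hence with every $p_j$. Taking $v$ to be constantly $o$ gives $\sum_ip_i=1$. If $\cl M=\bb C$, then $A_i=\gamma(X_i(o))$ has a scalar square.

It remains to prove the inequality. Write $X_i=X_i(o)$, and regard $\gamma_m$ and $X_i^m$ as elements of $M_k(\cl M)$. By Proposition~\ref{linear} and \eqref{UU},
\begin{equation}\label{orth}
\sum_mX_i^mX_j^m=0\quad(i\ne j),\qquad \sum_iX_i^*X_i=1.
\end{equation}
Take a character of the commutative C$^*$-algebra generated by the $p_i$, and let $\beta_i$ be its value at $p_i^{1/2}$. We must show that $\sum_i\beta_i\le\sqrt d$.

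Extend the character to a state of $M_k(\cl M)$ and work in its GNS representation. The cyclic unit vector $\xi_0$ belongs to the joint eigenspace
\[
\cl K=\{\xi: p_i\xi=\beta_i^2\xi\text{ for all } i\},
\]
which is invariant under every $A_j$. Let $I_0=\{i:\beta_i>0\}$. The operators $\Gamma_i=\beta_i^{-1}A_i|_{\cl K}$, $i\in I_0$, are anticommuting self-adjoint unitaries on $\cl K$. They therefore generate a \emph{finite} group $\cl G$.

For a unit vector $\xi\in\cl K$ we have
\[
\Big(\sum_i\beta_i\Big)\xi=\sum_{i\in I_0}A_i\Gamma_i\xi=\sum_{m=1}^d\gamma_m\sum_{i\in I_0}X_i^m\Gamma_i\xi.
\]
The Cauchy--Schwarz inequality and \eqref{orth} now give
\[
\Big(\sum_i\beta_i\Big)^2\le d\sum_m\Big\|\sum_{i\in I_0}X_i^m\Gamma_i\xi\Big\|^2
=d\sum_{i\in I_0}\langle X_i^*X_i\Gamma_i\xi,\Gamma_i\xi\rangle.
\]
Put $\xi=g\xi_0$ and average over $g\in\cl G$. Since $g\mapsto\Gamma_ig$ permutes $\cl G$, the right side becomes
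\[
\frac d{|\cl G|}\sum_{g\in\cl G}\sum_{i\in I_0}\langle X_i^*X_ig\xi_0,g\xi_0\rangle,
\]
and this is at most $d$ by \eqref{orth}.
\end{proof}

The point is that the bound does not depend on $|I|$. Since $1=\sum_ip_i\le(\max_ip_i^{1/2})\sum_ip_i^{1/2}$ on the joint spectrum, we also have
\begin{equation}\label{atom}
\max_ip_i\geq 1/d
\end{equation}
at every point of that spectrum.

We next compare the operators that come from two different powers.

\begin{prop}\label{minor}
Let $\sigma:I\to J$ be a map. Suppose that $G$ contains copies of $D^I$ and $D^J$, and that $w\in D^J$ is adjacent in $G$ to every neighbor of $w\circ\sigma$ in $D^I$. For a representation of $(G,H)$, let $p_i^I$ and $p_j^J$ be the operators attached to the two copies. Then
\[
p_j^J=\sum_{i\in\sigma^{-1}(j)}p_i^I\qquad\text{for all } j\in J.
\]
\end{prop}
\begin{proof}
We use superscripts to distinguish the copies. By \eqref{UU}, $U^J(w)^*U^I(v)=\lambda1$ for each neighbor $v$ of $w\circ\sigma$. Multiply by $T_I(w\circ\sigma,v)$ and sum over $v$. Since $T_IU^I=\lambda U^I$ and $\lambda\neq0$, we get $U^J(w)^*U^I(w\circ\sigma)=1$. Both factors come from isometries, so $U^J(w)=U^I(w\circ\sigma)$.

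Proposition~\ref{linear}(1) and \eqref{Xdef} then give $X_j^J=\sum_{i\in\sigma^{-1}(j)}X_i^I$, and hence $A_j^J=\sum_{i\in\sigma^{-1}(j)}A_i^I$. On squaring, the cross terms cancel by anticommutation.
\end{proof}

\section{Reduction of Graph Homomorphisms}

Let $F$ be a graph and let $N\ge1$. A {\bf cell} of $F$ is the empty set, a one-vertex set, or an edge. For a cell $c$, let $L(c)$ be the set of proper 3-colorings of $c$; it has $1$, $3$ or $6$ elements. A {\bf context} is an $N$-tuple $s=(c_1,\dots,c_N)$ of cells, and we put $L(s)=\prod_rL(c_r)$. We write $s'\le s$ if $c'_r\subseteq c_r$ for all $r$. In that case restriction gives a map $i\mapsto i|_{s'}$ from $L(s)$ to $L(s')$.

\begin{defn}
The graph $F_N$ has as vertices the pairs $(s,v)$, where $s$ is a context and $v:L(s)\to V(D)$. For $s'\le s$, equality allowed, we join $(s,v)$ to $(s',w)$ if
\[
v(i)\sim w(i|_{s'})\qquad\text{for all } i\in L(s).
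\]
There are no other edges.
\end{defn}

The graph $F_N$ has no loops, and it has at most $(1+|V(F)|+|E(F)|)^Nd^{6^N}$ vertices. For fixed $H$ and $N$ it can be constructed in polynomial time.

\begin{prop}\label{complete}
If $(F,K_3)$ has a representation in $\cl M$, then $(F_N,H)$ has an oracular representation in $\cl M^{\otimes N}$.
\end{prop}
\begin{proof}
For a cell $c$ and $j\in L(c)$, put $E^c_j=\prod_{y\in c}E_{y,j(y)}$. By Lemma~\ref{K3} these form a PVM, since the product is zero for an improper coloring. For a context $s$ and $i\in L(s)$, put $E_i^s=E^{c_1}_{i_1}\otimes\dots\otimes E^{c_N}_{i_N}$. When $s'\le s$, the projection $E^{s'}_{i'}$ is the sum of the $E_i^s$ with $i|_{s'}=i'$. Define
\[
E_{(s,v),x}=\sum_{i:\,v(i)=x}E_i^s.
\]
Suppose that $(s,v)\sim(s',w)$ with $s'\le s$. Then $E_{(s,v),x}$ and $E_{(s',w),x'}$ commute. Their product is the sum of the $E_i^s$ with $v(i)=x$ and $w(i|_{s'})=x'$, and this sum is empty unless $x\sim x'$.
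\end{proof}

For the converse, note that each context $s$ spans a copy of $D^{L(s)}$ in $F_N$. A strategy for $(F_N,H)$ therefore gives operators $p_i^s$, $i\in L(s)$, by \eqref{pdef}. For a representation, Proposition~\ref{minor} shows that
\begin{equation}\label{marg}
p^{s'}_{i'}=\sum_{i:\ i|_{s'}=i'}p_i^s\qquad\text{whenever } s'\le s.
\end{equation}
We say that $s$ has {\bf length at most $r$} if its cells after the $r$th are empty. Given such an $s$, with $r<N$, we let $sc$ be the context obtained by placing the cell $c$ in position $r+1$. Thus $L(sc)=L(s)\times L(c)$. We write $1_S(b)$ for the spectral projection of a self-adjoint operator $b$ on a set $S$.

\begin{prop}\label{sound}
Let $N\geq3d$. If $(F_N,H)$ has a representation in $\cl M$, then $(F,K_3)$ has a representation in a nonzero corner of $M_k(\cl M)$. If $\cl M=\bb C$, then $F\to K_3$.
\end{prop}
\begin{proof}
Put $\Phi^s=\sum_{i\in L(s)}(p_i^s)^{1/2}$ and $\delta=1/(3\sqrt d)$. Let $r\in\{0,\dots,N\}$ be the largest integer for which some context $s$ of length at most $r$ satisfies
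\[
1_{[1+r\delta,\infty)}(\Phi^s)\neq0.
\]
The value $r=0$ qualifies, because $\Phi^s=1$ when all the cells of $s$ are empty. By Theorem~\ref{clifford}, $\Phi^s\le\sqrt d<1+N\delta$, so $r<N$. Fix such an $s$. By \eqref{atom} there is an $i\in L(s)$ for which the projection
\[
P=1_{[1+r\delta,\infty)}(\Phi^s)\,1_{[1/d,1]}(p_i^s)
\]
is nonzero. Write $p=p_i^s$. For each cell $c$ and each $j\in L(c)$, define
\[
q_j^c=p^{sc}_{(i,j)},\qquad Q_j^c=P\,1_{(0,\infty)}(2q_j^c-p).
\]

Fix $c$. The operators attached to the context $sc$ generate an abelian von Neumann algebra. By \eqref{marg} it contains $p$, $P$, and the $q_j^{c'}$ and $Q_j^{c'}$ for all $c'\subseteq c$. So we may treat these operators as functions. Since $\sum_jq_j^c=p$, the $Q_j^c$ are pairwise orthogonal subprojections of $P$.

We claim that $R=P-\sum_jQ_j^c$ is zero. On $R$ we have $p\geq1/d$ and $q_j^c\le p/2$ for all $j$. Therefore, on $R$,
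\[
\sum_j(q_j^c)^{1/2}\geq(2/p)^{1/2}\sum_jq_j^c=(2p)^{1/2}\geq p^{1/2}+\frac{\sqrt2-1}{\sqrt d}\geq p^{1/2}+\delta.
\]
For every other $i'\in L(s)$, subadditivity of the square root gives $\sum_j(p^{sc}_{(i',j)})^{1/2}\geq(p^s_{i'})^{1/2}$. Hence $\Phi^{sc}\geq\Phi^s+\delta\geq1+(r+1)\delta$ on $R$. The maximality of $r$ forces $R=0$.

Thus $\{Q^c_j\}_j$ is a PVM in $PM_k(\cl M)P$ for every cell $c$. In particular, each vertex $y$ of $F$ receives a PVM $\{Q^{\{y\}}_\alpha\}_{\alpha=1}^3$. Let $c=\{y,z\}$ be an edge and let $j\in L(c)$. By \eqref{marg}, $q_j^c\le q^{\{y\}}_{j(y)}$, so $Q_j^c\le Q^{\{y\}}_{j(y)}$. Likewise $Q_j^c\le Q^{\{z\}}_{j(z)}$. As $j(y)\neq j(z)$, we get $Q_j^cQ^{\{y\}}_\alpha Q^{\{z\}}_\alpha=0$ for every color $\alpha$. Summing over $j$ gives $Q^{\{y\}}_\alpha Q^{\{z\}}_\alpha=0$, as required.

If $\cl M=\bb C$, then all the $p_i^s$ are scalars. Each $Q^{\{y\}}_\alpha$ is then $0$ or $1$, and we have a classical coloring.
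\end{proof}

Propositions~\ref{complete} and~\ref{sound}, with the closure properties noted in Section~2, give our main result.

\begin{thm}\label{main}
Let $H$ be a non-bipartite graph and let $N\geq3|V(H)|$. For every graph $F$ and every $t\in\{l,q,qa,qc,C^*\}$,
\[
F\tto{t}K_3\quad\text{if and only if}\quad F_N\tto{t}H.
\]
When these hold, the representation of $(F_N,H)$ can be chosen to be oracular.
\end{thm}

\begin{thm}\label{dichotomy}
Fix a graph $H$. If $H$ is bipartite, then the five relations $G\tto{t}H$ coincide and can be decided in polynomial time. If $H$ is not bipartite, then, given $G$, deciding whether
\begin{enumerate}
\item $\cl A(G,H)$ has an abelian representation is NP-complete;
\item $\cl A(G,H)$ has a finite dimensional representation is RE-complete;
\item $\cl A(G,H)$ has a representation in $\cl R^\omega$ is $\Pi_2$-complete;
\item $\cl A(G,H)$ has a tracial state is coRE-complete;
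\item $\cl A(G,H)$ exists is coRE-complete.
\end{enumerate}
The same classification holds for oracular representations.
\end{thm}
\begin{proof}
The bipartite case is Proposition~\ref{bip}. Suppose that $H$ is not bipartite. Item (1) follows from Theorem~\ref{main} and the NP-completeness of 3-coloring. For (2)--(5), statement (A3) and Theorem~\ref{main} reduce the corresponding problem for arbitrary synchronous games to the problem for $H$, in both its ordinary and its oracular form. Conversely, both forms are special cases of the problem for synchronous games; for the oracular form one adds a question for each edge of $G$. Now apply (A4).
\end{proof}

Item (5) answers the question in \cite[Remark 4.15]{OP} for every target. Ortiz and Paulsen also considered the relation $G\tto{B}H$, which by \cite{CMRSSW} is equivalent to $\vartheta(\overline G)\le\vartheta(\overline H)$. They showed that it follows from $G\tto{C^*}H$, and asked about the converse \cite[Proposition 4.4 and Remark 4.5]{OP}.

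\begin{cor}
For each non-bipartite $H$, none of the implications
\[
G\to H\Rightarrow G\tto{q}H\Rightarrow G\tto{qa}H\Rightarrow G\tto{qc}H\Rightarrow G\tto{C^*}H\Rightarrow G\tto{B}H
\]
can be reversed for all $G$.
\end{cor}
\begin{proof}
For the first three, the problems on the two sides are complete for different classes. For the fourth, apply (A3) and Theorem~\ref{main} to the game in (A5). For the last, the inequality $\vartheta(\overline G)\le\vartheta(\overline H)$ is a first order statement about real numbers and so is decidable, whereas $G\tto{C^*}H$ is not.
\end{proof}

\begin{remark}
The list of models in Theorem~\ref{main} cannot be extended to arbitrary $*$-algebras. By \cite{HMPS}, the $*$-algebra given by the relations for $(G,K_4)$ is nonzero for every $G$, while the one for $(K_4,K_3)$ is zero.
\end{remark}

\section{Approximate Graph Homomorphisms}

A {\bf weighted graph} is a graph $G$ with a rational probability distribution $\pi$ on its edges. The {\bf error} of a strategy for $(G,H)$ in a tracial algebra is
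\[
\err=\sum_{\{v,w\}\in E(G)}\pi(\{v,w\})\sum_{x\nsim x'}\tau(E_{v,x}E_{w,x'}).
\]
We write $\|b\|_2=\tau(b^*b)^{1/2}$, and we give matrix algebras over $\cl M$ and their corners the normalized trace.

Let $(F,\pi)$ be a weighted graph, and fix an orientation of each edge. A tuple $e=(e_1,\dots,e_N)$ of edges is a context. The vertices $(s,v)$ with $s\le e$ span a copy of the fixed graph $Z=(K_2)_N$ in $F_N$. We weight $F_N$ by drawing $e_1,\dots,e_N$ independently from $\pi$, and then drawing a uniformly random edge of this copy.

We need a rounding lemma of a standard kind.

\begin{lemma}\label{round}
Let $P,Q_1,Q_2,Q_3$ be projections in a tracial algebra, and put
\[
\delta=\Big\|P-\sum_\alpha Q_\alpha\Big\|_2+\sum_{\alpha<\beta}\|Q_\alpha Q_\beta\|_2.
\]
Then there are projections $\widetilde Q_\alpha$ with sum $P$ such that $\|\widetilde Q_\alpha-Q_\alpha\|_2\le9\delta$.
\end{lemma}
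\begin{proof}
For projections $P'$ and $Q$, let $\widetilde Q\le P'$ be the range projection of $P'Q$. Then $\tau(\widetilde Q)\le\tau(Q)$ and $\widetilde QQ=P'Q$, whence
\[
\|\widetilde Q-Q\|_2\le\sqrt2\,\|(1-P')Q\|_2.
\]
Also $(1-P)Q_\alpha=(\sum_\beta Q_\beta-P)Q_\alpha-\sum_{\beta\ne\alpha}Q_\beta Q_\alpha$ has 2-norm at most $\delta$. Taking $P'=P$ gives $\widetilde Q_1$ within $2\delta$ of $Q_1$. For $P'=P-\widetilde Q_1$ we have $\|(1-P')Q_2\|_2\le4\delta$, which gives $\widetilde Q_2$ within $6\delta$ of $Q_2$. Finally put $\widetilde Q_3=P-\widetilde Q_1-\widetilde Q_2$.
\end{proof}

\begin{thm}\label{robust}
For every non-bipartite $H$ and every $\eta>0$ there are $N$ and $\varepsilon>0$ with the following property. If $F$ is a weighted graph and $(F_N,H)$ has a strategy of error less than $\varepsilon$ in a tracial algebra $\cl M$, then $(F,K_3)$ has a strategy of error less than $\eta$ in a nonzero corner of $M_k(\cl M)$.
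\end{thm}
\begin{proof}
Put $\eta'=\eta/5000$, and choose $N$ with $\eta'N/d^2\geq56$. Consider any strategy for $(F_N,H)$. Let $e$ be an $N$-tuple of edges, let $0\le r<N$, and let $s=(e_1,\dots,e_r,\emptyset,\dots,\emptyset)$. For $i\in L(s)$, $\rho\in(0,1)$, a vertex $y$ of $F$ and a color $\alpha$, put
\begin{gather*}
P=1_{(\rho,1]}\big((p_i^s)^2\big),\qquad Q_\alpha^y=1_{(\rho,1]}\big((p^{s\{y\}}_{(i,\alpha)})^2\big),\\
\Delta_y=\Big\|P-\sum_\alpha Q_\alpha^y\Big\|_2^2+\sum_{\alpha<\beta}\|Q_\alpha^yQ_\beta^y\|_2^2.
\end{gather*}
Writing $e_{r+1}=\{y,z\}$, define
\[
\Delta=\Delta_y+\Delta_z+\sum_\alpha\|Q_\alpha^yQ_\alpha^z\|_2^2,\qquad
\Xi=\sum_{r=0}^{N-1}\sum_{i\in L(s)}\int_0^1\big(\eta'\tau(P)-\Delta\big)\,d\rho.
\]
The number $\Xi$ depends only on the restriction of the strategy to the copy of $Z$ determined by $e$. Let $\err_Z$ be the error of this restriction for the uniform weighting.

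\emph{Step 1: if $\err_Z=0$, then $\Xi\geq2$.} In this case the restriction is a representation, since $\tau$ is faithful. For fixed $r$ and $i$, all the operators above lie in the abelian algebra attached to the context $se_{r+1}$, and $\Delta$ is the trace of a function bounded by $27$.

At a point of the joint spectrum, let $p$ be the value of $p_i^s$ and let $q_j$ be the value of $p^{se_{r+1}}_{(i,j)}$. Let $q=q_{j_0}$ be the largest of the $q_j$. By \eqref{marg}, the value of $p^{s\{y\}}_{(i,\alpha)}$ lies in $[q,p]$ if $\alpha=j_0(y)$ and is at most $p-q$ otherwise. The same holds for $z$. So the function vanishes at this point when $\rho\geq p^2$, and also when $(p-q)^2\le\rho<q^2$. The remaining values of $\rho$ have measure at most
\[
(p-q)^2+p^2-q^2=2p(p-q)\le2\Big(p^2-\sum_jq_j^2\Big).
\]
Therefore
\[
\int_0^1\Delta\,d\rho\le54\,\tau\Big((p_i^s)^2-\sum_j(p^{se_{r+1}}_{(i,j)})^2\Big).
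\]
Summed over $i$ and $r$, the right side telescopes to at most $54$. On the other hand, \eqref{atom} gives
\[
\sum_i\int_0^1\tau(P)\,d\rho=\sum_i\tau\big((p_i^s)^2\big)\geq d^{-2}
\]
for each $r$. Hence $\Xi\geq\eta'N/d^2-54\geq2$.

\emph{Step 2: there is a constant $\kappa>0$, depending only on $H$ and $\eta$, such that $\Xi\geq1-\kappa\err_Z$.} Let $\cl F$ be the universal unital C$^*$-algebra generated by one PVM with outcomes $V(H)$ for each vertex of $Z$. Every strategy for $(Z,H)$ in a tracial algebra induces a tracial state on $\cl F$. Every tracial state arises in this way, by the GNS construction.

On expanding the 2-norms, we see that $\Xi$ is a fixed linear combination of integrals
\[
\int_0^1\tau\big(1_{(\rho,1]}(b)\,1_{(\rho,1]}(b')\big)\,d\rho,
\]
where $b$ and $b'$ are the images of fixed positive contractions in $M_k(\cl F)$. As in \cite{Co}, let $\nu$ be the joint spectral measure of left multiplication by $b$ and right multiplication by $b'$, at the unit vector $1$ of $L^2(M_k(\cl M),\tau)$. This is a probability measure on $[0,1]^2$ with moments $\tau(b^mb'^n)$, and the integral above equals $\int\min(\rho_1,\rho_2)\,d\nu(\rho_1,\rho_2)$. By the Stone--Weierstrass theorem, $\Xi$ is thus a continuous function on the weak$^*$ compact space of tracial states of $\cl F$. So is $\err_Z$.

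By Step 1, $\err_Z$ is bounded away from zero on the compact set where $\Xi\le1$. Since $\Xi$ is bounded, a suitable $\kappa$ exists.

\emph{Step 3: rounding.} Put $\varepsilon=1/\kappa$, and suppose that the strategy for $(F_N,H)$ has error less than $\varepsilon$. This error is the mean of $\err_Z$ over $e$, so the mean of $\Xi$ is positive. Hence we can fix $r$, $e_1,\dots,e_r$, $i$ and $\rho$ such that
\[
\bb E_{e_{r+1}\sim\pi}\,\Delta<\eta'\tau(P).
\]
In particular $P\neq0$. The projections $P$ and $Q^y_\alpha$ are now fixed. Lemma~\ref{round} gives, for each vertex $y$, a PVM $\{\widetilde Q^y_\alpha\}_\alpha$ in $PM_k(\cl M)P$ with $\|\widetilde Q_\alpha^y-Q_\alpha^y\|_2\le18\Delta_y^{1/2}$. For $e_{r+1}=\{y,z\}$ it follows that $\|\widetilde Q_\alpha^y\widetilde Q_\alpha^z\|_2\le37\Delta^{1/2}$. So $\sum_\alpha\tau(\widetilde Q_\alpha^y\widetilde Q_\alpha^z)\le5000\Delta$. Averaging over the edge and dividing by $\tau(P)$, we find that these PVMs have error less than $\eta$.
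\end{proof}

\begin{cor}\label{gap}
For every non-bipartite $H$ there is an $\varepsilon_H>0$ such that it is RE-hard to distinguish the following two cases for a weighted graph $G$:
\begin{enumerate}
\item $(G,H)$ has a finite dimensional oracular representation;
\item every strategy for $(G,H)$ in a matrix algebra has error at least $\varepsilon_H$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Proposition~\ref{complete} and Theorem~\ref{robust} to the graphs in (A6), with $\eta=\eta_0$.
\end{proof}

\begin{remark}
In Propositions~\ref{linear}, \ref{minor} and~\ref{sound} and Theorems~\ref{clifford} and~\ref{robust}, the target graph enters only through the vectors $u_x$. These results therefore remain true, with the same $D$ and with $d=|V(H')|$, for any target $H'$ with $\vartheta(\overline{H'})=\vartheta(\overline H)$. If also $H\to H'$, then in each model it is as hard to distinguish $G\tto{t}H$ from the failure of $G\tto{t}H'$ as it is to decide 3-colorability. Our method does not reach this promise problem for arbitrary pairs $H\to H'$.
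\end{remark}

\section*{Appendix: Background Material}

We use two descriptions of the theta function of the complement of a graph $H$ with at least one edge.

\begin{itemize}
\item[(A1)] $\vartheta(\overline H)$ is the least $\theta\geq2$ for which there are unit vectors $u_x\in\bb R^{|V(H)|}$ with $\langle u_x,u_{x'}\rangle=-1/(\theta-1)$ for all $x\sim x'$ \cite{KMS}.
\item[(A2)] $\vartheta(\overline H)$ is the maximum of $1-\lambda_{\max}(W)/\lambda_{\min}(W)$ over the nonzero real symmetric matrices $W$ with $W(x,x')=0$ unless $x\sim x'$ \cite[Theorem 6]{Lo}.
\end{itemize}

A {\bf synchronous game} is given by finite sets of questions and answers, together with a list of forbidden pairs of question--answer pairs. It has a {\bf perfect $t$-strategy} if some algebra of the kind listed for $t$ in Section~2 contains PVMs $\{E_{v,x}\}_x$, one for each question $v$, with $E_{v,x}E_{w,x'}=0$ for every forbidden pair. The following facts are used only to draw consequences from Theorems~\ref{main} and~\ref{robust}. Completeness for RE, coRE and $\Pi_2$ refers to computable many-one reductions.

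\begin{itemize}
\item[(A3)] From a synchronous game one can compute a graph $F$ such that, for each $t\in\{l,q,qa,qc,C^*\}$, the game has a perfect $t$-strategy if and only if $F\tto{t}K_3$ \cite{Ha}.
\item[(A4)] Deciding whether a synchronous game has a perfect $t$-strategy is RE-complete for $t=q$ \cite{JNVWY}, $\Pi_2$-complete for $t=qa$ \cite{MNY}, and coRE-complete for $t=qc$ and $t=C^*$ \cite{Sl,KPS,PS}.
\item[(A5)] There is a synchronous game with a perfect $C^*$-strategy and no perfect $qc$-strategy \cite{PS}.
\item[(A6)] There are a constant $\eta_0>0$ and a computable map from Turing machines to weighted graphs $F$ with the following property. If the machine halts, then $F\tto{q}K_3$. Otherwise every strategy for $(F,K_3)$ in a matrix algebra has error at least $\eta_0$ \cite{CM}.
\end{itemize}

\end{document}
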